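# Planar easy-axis Heisenberg ferromagnets: a logarithmic lower bound on the Curie temperature without decoupling

Claude

*Autonomous unpublished manuscript*

## Abstract

Atomically thin ferromagnets owe their order to anisotropies that are much weaker than the exchange interaction. For the spin-1/2 square lattice with exchange strength $J$ and easy-axis anisotropy $\Delta$, the Tyablikov decoupling predicts a Curie temperature of order $J/\ln(1/\Delta)$, with no control of the error. We prove, for the exact quantum model and small $\Delta$, that
$$T_{\rm C}\ \ge\ \frac{cJ}{\ln(1/\Delta)\,\ln\ln(1/\Delta)} .$$
The predicted law therefore holds as a lower bound, up to a double logarithm. We first show that the isotropic magnet remains stiff up to distances $\exp[c(J/T)/\ln(J/T)]$. A concentration inequality of Lee–Yang type then converts this stiffness into a Peierls estimate. Reflection positivity is not used.

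## I. Introduction

Magnetic films proposed for spin wave logic are only a few atoms thick, and ferromagnetism has been observed down to a single layer [1]. An isotropic layer cannot order [2]. How the Curie temperature depends on a small anisotropy is therefore a basic question about these materials.

Vanherck, Sorée and Magnus [3] studied the spin-1/2 Hamiltonian
$$H=-J\sum_{\langle xy\rangle}\Big[(1-\Delta)(S^X_xS^X_y+S^Y_xS^Y_y)+(1+\Delta)S^Z_xS^Z_y\Big]\tag{1}$$
with double-time Green's functions and the Tyablikov decoupling. On the square lattice their easy-axis formula gives $T_{\rm C}\sim\pi J/\ln(1/\Delta)$ as $\Delta\to0^+$. Renormalization group calculations agree at leading order [4]. Neither method bounds its error.

Rigorous results are much weaker. Ginibre proved order for strong anisotropy [5]. Kennedy proved it for every $\Delta>0$ at sufficiently low temperature [6], without reaching the logarithmic scale. The chessboard method for classical spins is unavailable, because reflection positivity fails for the quantum ferromagnet [7]. In the opposite direction, and for classical spins only, Pei recently obtained an upper bound of order $(\ln 1/\Delta)^{-1/2}$ [8].

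The three-dimensional isotropic ferromagnet was recently shown to order [9], and Klippel adapted that proof to the interchange process [10]. We take three tools from these works: pins, negative dependence, and a random walk among the unpinned loops. Their arguments rely on transience and treat isotropic exchange. Here a recurrent walk must be controlled over almost exponentially large distances, and the result must then be carried over to $\Delta>0$.

Let $\sigma(T,\Delta)$ be the spontaneous magnetization of (1) on the square lattice. It is the limit of $2\langle S^Z_x\rangle$ as a field along $Z$ decreases to zero after the thermodynamic limit. Put $T_{\rm C}=\sup\{T:\sigma>0\}$ and $k_{\rm B}=1$.

**Theorem.** *There are $c,\Delta_0>0$ such that $\sigma(T,\Delta)>0$ whenever $0<\Delta<\Delta_0$ and*
$$\Delta^{1/10}\ \le\ \frac TJ\ \le\ \frac{c}{\ln(1/\Delta)\,\ln\ln(1/\Delta)} .$$
*In particular, $T_{\rm C}\ge cJ/[\ln(1/\Delta)\ln\ln(1/\Delta)]$.*

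Section II introduces the loop formalism. Section III treats the isotropic magnet. Section IV proves the theorem and discusses it. Auxiliary proofs are collected in the appendices.

## II. Random loops

### A. Representation

We work on a large torus $\Lambda$ whose side is a multiple of all lengths introduced below. Put $\beta=J(1-\Delta)/2T$ and $\varepsilon=2\Delta/(1-\Delta)$. Up to a constant, $H/T=\beta\hat H$, where
$$\hat H=\sum_{\langle xy\rangle}\Big[(1-X_{xy})+\tfrac\varepsilon2(1-\sigma_x\sigma_y)\Big].$$
Here $X_{xy}$ exchanges two spins and $\sigma_x=2S^Z_x$. It suffices to prove order for large $\beta$ and
$$e^{-c_1\beta/\ln\beta}\le\varepsilon\le\beta^{-10},\tag{2}$$
with a small constant $c_1$. All constants and $o(1)$ terms are uniform in $\Lambda$ and in $\varepsilon$ satisfying (2).

We use Tóth's representation, with random-cluster bonds for the anisotropy [11]. On each edge and along the time circle $[0,\beta)$, place Poisson *crosses* at rate 1 and *bridges* at rate $\varepsilon$. Write $E_0$ for this expectation. World lines jump at crosses and close into *loops*, and bridges join loops into *clusters*.

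Then $Z={\rm Tr}\,e^{-\beta\hat H}=E_0\,2^{\#\text{clusters}}$. Let $\mu$ be the measure with this weight. Spins are obtained by giving the clusters independent fair signs, so $\langle\sigma_x\sigma_y\rangle=\mu(x\leftrightarrow y)$.

In $\mu$, and in the pinned measures below, adding a mark changes the weight by a factor in $[\frac12,2]$. For a bridge the factor is at most 1. Hence crosses and bridges are dominated by Poisson processes of rates 2 and $\varepsilon$ [12]. Also, a prescribed ordered pattern of crosses in a bounded region has probability bounded below, given everything outside that region.

Cut the loops at a set $P$ of time-zero points, called *ports*. The arc from a port to the next port is a *wire*. The clusters meeting $P$ fall into *pieces*. A wire is *free* if its piece contains no other wire, and *bare* if it carries no bridge. Bare wires are free.

Let $Z_P=E_0\,2^{\#\text{clusters avoiding }P}\le Z$, with measure $\mu_P$ and expectation $E_P$. For the product vectors $|x\rangle=\bigotimes_p(|{\uparrow}\rangle+x_p|{\downarrow}\rangle)$ and $\langle y|=\bigotimes_q(\langle{\uparrow}|+y_q\langle{\downarrow}|)$,
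$$\langle y|\,{\rm Tr}_{\Lambda\setminus P}\,e^{-\beta\hat H}|x\rangle=Z_P\,E_P\prod_{\text{pieces}}\Big(1+\prod_{\text{wires }p\to q\text{ in the piece}}x_py_q\Big).\tag{3}$$

For $\varepsilon=0$ we also use random *pins*. Pin each time-zero site $x$ independently with probability $\alpha_x$, and give weight 2 only to loops without a pin. This defines $\mu_\alpha$ and $Z_\alpha$. The notation $\alpha\cup U$ means that the points of $U$, which may lie at another time, are pinned as well. Points on unpinned loops are *holes*. All other points are *available*.

### B. Concentration

**Lemma 1.**

*(a) Let $F=\sum_{\text{free }p\to q}a_pb_q$ with $a_p,b_q\in[-1,1]$. For $|\zeta|\le\frac12$,*
$$\ln E_P\,e^{\zeta(F-E_PF)}\le C\zeta^2|P| .\tag{4}$$
*If a measure $\nu$ has relative entropy at most $\gamma^2|P|$ with respect to $\mu_P$, where $\gamma\le\frac12$, then*
$$|E_\nu F-E_PF|\le C\gamma|P| .\tag{5}$$

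*(b) Let $\varepsilon=0$, and let $V,V'$ be sets of deterministic pins. The number of points of $V$ whose next pin lies in $V'$ is distributed as a sum of independent Bernoulli variables.*

The proof is in Appendix A. Part (b) is the negative dependence of [9], which builds on [13]. Part (a) combines the Lee–Yang method of Asano, Suzuki and Fisher [14] with the known principle that zero-free regions control fluctuations [15].

### C. The walk among the holes

Let $\varepsilon=0$, and condition on the pins and the hole trajectories. Consider a walker on the available points. It crosses each edge between available sites at rate 1, using fresh randomness in every period. When a hole jumps onto its site, the walker takes the hole's previous site. A path that makes only these forced moves is called a *slot*.

Let $K(z,q)$ be the probability that $q$ is the next pin reached from $z$. On the pins, $K$ is doubly stochastic.

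**Lemma 2** ([9]; see also [10, Lemma 2.3]). *The remaining crosses are Poisson, conditioned on every remaining loop having a pin. The conditional law of the actual next pin after $z$ is $K(z,\cdot)$.*

Appendix B recalls the proof.

For a function $f$ from the pins to $[0,1]$, put $u=Kf$, with $u=0$ at holes. At a pin, $u$ denotes the value just after the pin. Define
$$\mathcal E(u)=\int_0^\beta\sum_{\langle xy\rangle\text{ available}}(u_x-u_y)^2\,dt .$$
Along slots, $u$ solves the backward heat equation. For any $\psi$, periodicity therefore gives
$$\int_0^\beta\sum(\psi'(u_x)-\psi'(u_y))(u_x-u_y)\,dt=\sum_{\text{pins}}[\psi(f)-\psi(u)].$$
Take first $\psi'(u)=2u$ and then $\psi'(u)=2(u\wedge a)$, with $\psi(0)=0$. This yields
$$2\mathcal E(u)=\sum_{\text{pins}}(f^2-u^2)=\sum_{p,q}K(p,q)(u_p-f_q)^2,\qquad \mathcal E(u\wedge a)\le a\sum f .\tag{6}$$

## III. Stiffness of the isotropic model

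### A. Return probabilities

Fix $\lambda=1/4000$ and a large constant $C_0$. Put
$$D=\lceil C_0\ln\beta\rceil,\qquad k=\lceil\lambda D\rceil,\qquad \rho=c_0/D ,$$
where $c_0$ is small in terms of $\lambda$. Write $z\to z'$ if the line leaving $z$ reaches $z'$ without first passing through a pin.

**Proposition 3.** *There is $c_2>0$ with the following property. Let $\varepsilon=0$ and let $\beta$ be large. Suppose every site has at least $\beta$ points of a time-zero set $P_0$ within distance $e^{c_2\beta/\ln\beta}$. If $\alpha=1$ on $P_0$, then*
$$\mu_\alpha(z\to z')\le\rho\quad\text{for all }z,z'\text{ at a common time.}\tag{7}$$

The proof is a continuity argument. Until the end of Section III C, we fix $h\in[0,1]$ and assume (7) for all $\alpha\ge h$ that equal 1 on $P_0$. We will deduce (7) for these $\alpha$ with $\rho/2$ in place of $\rho$.

A hole $z$ satisfies $z\to z$. For a set $U$ of at most $k$ points at a common time, it follows that $Z_{\alpha\cup U}/Z_\alpha\ge1-k\rho\ge\frac12$. Thus $\mu_{\alpha\cup U}\le2\mu_\alpha$. Under $\mu_{\alpha\cup U}$, the expected number of points of $U$ whose next pin is in $U$ is then at most $2|U|^2\rho$.

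If $U$ consists of holes, this number equals $|U|$. Using $\mu_\alpha\le2^{|U|}\mu_{\alpha\cup U}$, Lemma 1(b) and the arithmetic–geometric mean inequality, we obtain the pin test of [9]:
$$\mu_\alpha(U\text{ consists of holes})\le(4|U|\rho)^{|U|}.\tag{8}$$

### B. A multiscale inequality

Tile the torus by *base squares* of side $r_0=\lceil\beta^3\rceil$. Group them into dyadic squares of level $i$ and side $2^ir_0$. Only levels $i\le Cc_2\beta/\ln\beta$ occur.

The *segment* of a level-$i$ square consists of the first $D$ sites, at time zero, in row $i+1$ of its lower left base square. A *link* of level $i$ joins a level-$i$ square to an adjacent level-$i$ square or to its parent. A *frame* of level $j$ is a square made of at most $10\times10$ level-$j$ squares.

We work under $\mu_\alpha$ with a deterministic $f$ supported on $N_f\ge1$ deterministic pins, and set $t=0$. We also allow one extra pin at a time $t\ne0$, in which case $f$ is its indicator. Adding this pin increases probabilities by a factor of at most 2 and only removes holes.

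Let $\mathcal E_B$ denote the energy in the $5\times5$ array of base squares centred at $B$.

**Lemma 4.** *Each base square $B$ is "good" with probability at least $1-\beta^{-100}$. There are variables $\Theta_B\ge0$ with $E\Theta_B\le C$. For good squares there are also numbers $\bar u_a(B)\in[0,1]$, $0<a\le1$, with $\bar u=\bar u_1$, such that the following hold.*

1. *For adjacent good squares, $|\bar u_a(B)-\bar u_a(B')|^2\le\Theta_B\,\mathcal E_B(u\wedge a)/\beta$. Also $|\bar u_a(B)-\bar u(B)\wedge a|\le\beta^{-1/4}\mathcal E_B(u)^{1/2}$.*
2. *Each segment in a good square has fewer than $k$ holes. All but $50k$ of its points are "attached", meaning that they are available and satisfy $|u-\bar u(B)|\le\beta\,\mathcal E_B(u)^{1/2}$.*
3. *Fix a point $z$ over $B$ at time $t$, or a deterministic time-zero pin $z'$ over $B$. Outside an event of probability $\rho^2$, we have respectively*
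$$u(z)\le\bar u(B)+\rho^2\big(1+\mathcal E_B(u)^{1/2}\big),\qquad u(z')\ge\bar u(B)-\rho^2\big(1+\mathcal E_B(u)^{1/2}\big).$$

The proof, which uses (8), is in Appendix C.

Bad squares are rare, but Lemma 4 does not prevent them from forming long walls. The next two lemmas show that the walk conducts across such walls. They are proved by a joint induction on the level.

Take disjoint frames of level $j$. In them take $n$ pairs $(z_i,z_i')$ of the kind in Lemma 4(3), with each pair in one frame and at most $\beta$ pairs per frame. For a square $Y$ of side $\ell_Y$ in a frame, define
$$\vartheta(Y)=\sum_{\text{endpoints }z\text{ in that frame}}\frac{\ell_Y}{\ell_Y+{\rm dist}(Y,z)} .$$

**Lemma 5.** *There are random variables $\Theta,\Xi\ge0$ such that, simultaneously for all $a\in(0,1]$,*
$$\sum_i\big[u(z_i)\wedge a-u(z_i')\big]\le\sqrt{\Theta\,\mathcal E(u\wedge a)}+\Xi .\tag{9}$$
*With $B(z)$ the base square of $z$, they satisfy*
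$$E\Theta\le\frac C\beta\sum_{B\text{ base}}\vartheta(B)^2,\qquad E\Xi\le C\rho^2\sum_{\text{endpoints }z}\Big(1+E\,\mathcal E_{B(z)}(u)^{1/2}\Big)+\frac{\sqrt{nN_f}}\beta .$$

Next consider $n$ oriented links of level $i$, at mutual distances at least $100\cdot2^ir_0$. Let $V$ and $V'$ be the unions of their tail and head segments. Let $K'$ be the kernel of the same walk when the available points of $V\cup V'$ also stop it. Call the family *trapping* if each segment has fewer than $k$ holes and
$$K'(V,V):=\sum_{p,q\in V}K'(p,q)\ge0.9\,Dn .$$

**Lemma 6.** *A fixed family is trapping with probability at most $4e^{-Dn/60}$.*

*Proof of Lemma 6 at level $i$, given Lemma 5 at level $\max(i-1,0)$.* Put $U=V\cup V'$. First work under $\mu_{\alpha\cup U}$ with $f=1_V$, and let $\varphi$ be the total mass sent from $V$ to other pins. Pair the $D$ tail points of each link with its head points.

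For $a=1$, double stochasticity shows that the left side of (9) is at least $Dn-2\varphi$. Moreover $\mathcal E(u)\le Dn$ and $\sum_B\vartheta(B)^2\le CnD^2(i+1)$. Hence
$$Dn-2E\varphi\le CDn\Big(\sqrt{D(i+1)/\beta}+\rho^2\sqrt D+\beta^{-1}\Big)\le Dn/3$$
if $c_2$ is small. By Lemma 2, the number $N_V$ of actual wires from $V$ to $V$ has mean at most $2Dn/3$. Lemma 1(b) and Hoeffding's inequality give
$$\mu_{\alpha\cup U}(N_V\ge0.8\,Dn)\le e^{-Dn/30}.\tag{10}$$
With the extra pin, the bound is at most doubled.

Now return to $\mu_\alpha$. The weight of a family $\mathcal H$ of hole loops contains the factor $2^{|\mathcal H|}$ times the Poisson probability that all other loops are pinned. That probability increases if we only ask all other loops to meet a pin or $U$. Under this weaker conditioning, Lemma 2 gives $EN_V=K'(V,V)$. For a trapping family, $N_V\ge0.8Dn$ therefore has conditional probability at least $\frac12$. Thus
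$$\mu_\alpha(\text{trapping})\le\frac2{Z_\alpha}\,E_0\Big[1_{\{N_V\ge0.8Dn\}}\sum_{\mathcal H}2^{|\mathcal H|}\Big].$$
Here $\mathcal H$ ranges over families of unpinned loops that include every unpinned loop avoiding $U$ and contain at most $2kn$ points of $U$.

Such a family is determined by its intersection with $U$. The sum is therefore at most the weight of $\mu_{\alpha\cup U}$ times $\sum_{l\le2kn}\binom{2Dn}{l}2^l\le e^{Dn/60}$. Since $Z_{\alpha\cup U}\le Z_\alpha$, (10) gives the claim. ∎

*Proof of Lemma 5 at level $j$, given Lemma 6 at levels up to $j$.* For $j=0$ no links are used, so the induction can start.

Summing over levels, of which there are fewer than $\beta$, gives
$$\sum_Y\vartheta(Y)^2\le\beta^4n,\qquad\sum_{Y\text{ near }Y_0}\vartheta(Y)^2\le C\beta^2\vartheta(Y_0)^2 .\tag{11}$$
Here "near" means $\ell_Y\le2\ell_{Y_0}$ and ${\rm dist}(Y,Y_0)\le10\ell_{Y_0}$. The second bound follows from the case of one endpoint by Minkowski's inequality.

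*Trapping families are sparse.* The *type* of a link is its level together with the dyadic size of $\vartheta$ at its smaller square (either square, if they have equal size). There are at most $C\beta^2$ types.

If $n'$ is at least a fraction $\beta^{-100}$ of the number of links of a type, that type contains at most $(2e\beta^{100})^{n'}$ oriented families of size $n'$. By Lemma 6 and the choice of $C_0$, none of these families is trapping, except with probability $\beta^{-3}$.

*Broken links.* Consider links whose two segments lie in good base squares. Let $d\ge0$ be the difference of the two values of $\bar u$, and orient the link from the larger value to the smaller. Sort the links with $d\ge\beta^{-3}4^{-j}$ into classes according to:

- their type;
- the dyadic $d_0$ with $d\in[d_0,2d_0)$;
- the tail value of $\bar u$ modulo $10d_0$, to precision $d_0/10$;
- a bounded colouring that ensures the separation required in Lemma 6.

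There are at most $C\beta$ classes per type.

In each class, set aside the links with $\beta\mathcal E_B(u)^{1/2}>d_0/10$ at either end. By (6), there are at most $C\beta^2N_f/d_0^2$ of them. If $n'\ge100N_f/d_0^2$ links remain, call them *broken*.

We claim that the broken links of a class form a trapping family. The value of $u$ at an attached tail point differs by at least $d_0/2$ from zero, and also from its value at every attached head point in the class. Apply (6) to $K'$, extending $f$ by $u$ at the new stopping points. This does not change $u$. The attached tail points therefore send mass at most $4N_f/d_0^2$ to such targets.

All other targets outside $V$ are unattached head points or pins with $f>0$. They absorb mass at most $50kn'+N_f$. Hence
$$K'(V,V)\ge(D-100k)n'-5N_f/d_0^2\ge0.9\,Dn' ,$$
as claimed.

It follows that broken links form a fraction at most $C\beta^{-99}$ of each type. The unbroken links with $d\ge\beta^{-3}4^{-j}$ satisfy
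$$\sum d^2\le C\beta^5N_f .\tag{12}$$

*Stopping rule.* Call a square *sound* if its segment lies in a good base square and none of its links is broken. By (11) and Markov's inequality, except with probability $\beta^{-2}$,
$$\sum_{Y\text{ unsound}}\vartheta(Y)^2\le\beta^{-90}n .\tag{13}$$

Keep the frames whose level-$j$ squares are all sound. As in a Calderón–Zygmund decomposition, subdivide a square whenever its four children are sound. The final squares are the *leaves*. Call a pair *regular* if both its endpoints lie in leaves of level 0. An irregular pair contributes at least a constant to the sum in (13), so there are at most $C\beta^{-90}n$ irregular pairs.

For a base square $B$, let $g(B)$ be the value of $\bar u_a$ at the segment of the leaf containing $B$. The standard bound of a difference by the Riesz potential of the gradient gives
$$\sum_{i\text{ regular}}|g(B(z_i))-g(B(z_i'))|\le C\sum_{B\sim B'}\vartheta(B)\,|g(B)-g(B')| .\tag{14}$$
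By Lemma 4(1), edges between two level-0 leaves contribute at most $\sqrt{\Theta\,\mathcal E(u\wedge a)}$, where $\Theta=C\beta^{-1}\sum_B\vartheta(B)^2\Theta_B$.

For any other edge between different leaves, climb from the smaller leaf to the level of the larger one, and then cross one link. All these links are unbroken. A link starting at $Y$ is used only for edges on the boundary of $Y$, so its total coefficient in (14) is at most $C\beta\vartheta(Y)$.

Each such $Y$ is near an unsound child of the larger leaf. By (11) and (13), the links used have $\sum\vartheta(Y)^2\le C\beta^{-88}n$. Cauchy–Schwarz, (12) and Lemma 4(1) bound their contribution by $\beta^{-1}\sqrt{nN_f}+Cn\beta^{-2}$. The last term accounts for differences $d<\beta^{-3}4^{-j}$.

Finally, replace $g$ by $u$ at the endpoints, using Lemma 4(1) and 4(3). Let $\Xi$ collect all the errors, with a term 1 for each pair that is irregular or affected by an exceptional event. ∎

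### C. Closing the estimate

*Proof of Proposition 3.* Pin $z'$ and take $f=1_{z'}$. By Lemma 2, $\mu_\alpha(z\to z')\le2Eu(z)$.

Apply Lemma 5 to the single pair $(z,q)$, where $q\in P_0$ is within distance $e^{c_2\beta/\ln\beta}$ of $z$. Choose $a=u(z)$, so that $\mathcal E(u\wedge a)\le u(z)$ by (6). Then
$$u(z)\le u(q)+\sqrt{\Theta u(z)}+\Xi,\qquad\text{and so}\qquad u(z)\le2u(q)+\Theta+2\Xi .$$
Since $\sum_qu(q)\le1$, averaging over at least $\beta$ choices of $q$ gives
$$\mu_\alpha(z\to z')\le C\big(\beta^{-1}+c_2/\ln\beta+\rho^2\big)\le\rho/2$$
for small $c_2$.

On a fixed torus, the supremum of the left side over $\alpha\ge h$, $z$ and $z'$ is continuous in $h$. At $h=1$ every time-zero site is pinned and the lines are free random walks, so the supremum is at most $C/\beta$. It can never lie in $(\rho/2,\rho]$. It therefore stays below $\rho$ down to $h=0$. ∎

Lemma 5 now holds unconditionally for such $P_0$.

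### D. First consequence for the anisotropic model

Take for $P_0$ a sublattice of density about $\varepsilon$. Proposition 3 applies by (2), if $c_1$ is small. We mark isotropic quantities by a superscript 0.

When $P_0$ is pinned up, unequal neighbouring spins require a hole. Jensen's inequality gives
$$Z\ge Z^0_{P_0}\,e^{-4\rho\beta\varepsilon|\Lambda|}\ge2^{-|P_0|}\,Z^0\,e^{-4\rho\beta\varepsilon|\Lambda|}.$$
The function $\ln Z$ is convex in $\varepsilon$, with derivative $-\beta|\Lambda|\,\mu(x\not\leftrightarrow y)$ for neighbours $x,y$. Hence $\mu(x\not\leftrightarrow y)\le4\rho+C/\beta$.

For distinct $x,y$ at equal times, the loop representation also gives
$$\mu(\text{a bridgeless arc leads from }x\text{ to }y)\le2\langle S_x^-S_y^+\rangle\le\mu(\sigma_x\ne\sigma_y).$$
Consequently, at any fixed distance,
$$\mu(x\not\leftrightarrow y)=o(1),\qquad\mu(\text{a bridgeless arc leads from }x\text{ to }y)=o(1).\tag{15}$$

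## IV. Results and discussion

### A. Cost of a domain wall

We choose a large $M$, then a small $\delta$, then a large integer $w$, and finally let $\beta$ be large.

Put $n_0=\lceil\sqrt\beta/w\rceil$, and let $r$ be the multiple of $n_0$ nearest to $\delta/\sqrt\varepsilon$. Tile the torus by *cells* of side $r$, and divide each cell into $n_0^2$ *boxes*. By (2), a box has side at least $\beta^4$.

Each box contains an array of $n_b$ *blocks* of size $w\times w$. The blocks are separated from each other and from the box boundary, and cover at least half of the box.

A *pattern* selects one block per box, uniformly and independently. The selected sites are ports, so each cell has $N=n_0^2w^2=(1+o(1))\beta$ ports. For a cell $Q$, let $\hat Q$ be the $3\times3$ array of cells centred at $Q$. Its *patch* is the corresponding $(2M+1)\times(2M+1)$ array.

A *profile* assigns a number $s\in[-1,1]$ to each box, and hence to its ports. A port is *plus* if $s\ge\frac12$, *minus* if $s\le-\frac12$, and *mixed* otherwise. The cell $Q$ is *frustrated* if $\hat Q$ contains either

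- at least $N/20$ mixed ports, or
- at least $N/20$ ports of each sign.

Let $\Gamma$ be a set of $n$ cells with disjoint patches, and let $P$ be the set of ports in these patches. Define
$$X(s)=\sum_{\text{free }p\to q}(s_p-s_q)^2+\sum_{\text{non-free }p\to q}(1-s_p^2),\qquad G(P)=\min_sE_\mu X(s).$$
The minimum is over profiles that frustrate every cell of $\Gamma$.

**Lemma 7.** *The average of $G(P)$ over patterns is at least $c\delta^2\beta n$.*

*Proof.* Let $P^*\supset P$ be the pattern on the whole torus. Until the last step, wires refer to $P^*$. For $f$ supported in one patch, put $W(f)=\sum_{p\to q}(f_p-f_q)^2$.

*Isotropic stiffness.* Let $0\le f\le1$. Suppose $f\ge\frac34$ on $n'=\lceil N/20\rceil$ ports of $\hat Q$, and $f\le\frac14$ on $n'$ others. Pair these ports and apply Lemma 5 with $P_0=P^*$ and $a=1$. There is one block per box, so
$$\sum_B\vartheta(B)^2\le C\sum_{p,q\in\hat Q}\ln\frac{Cr}{r_0+|p-q|}\le C(N^2+Nw^2\ln r)\le C\beta^2 .$$
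For the same reason, $E\Xi=o(\beta)$. By Lemma 2 and (6), the conditional mean of $W(f)$ is $2\mathcal E(u)+\sum(f-u)^2$. Thus (9) gives $n'/2\le C\sqrt{\beta\,E^0_{P^*}W(f)}+o(\beta)$, that is,
$$E^0_{P^*}W(f)\ge c_3\beta .\tag{16}$$
The constant $c_3$ does not depend on $M$, $\delta$ or $w$.

*Transfer to $\mu$.* Put $\gamma=\delta+1/w$. The relative entropy of $\mu$ with respect to $\mu_{P^*}$ is at most the expected number of clusters meeting $P^*$. By (15), this is at most $(w^{-2}+o(1))|P^*|$.

The measure $\mu^0_{P^*}$ is $\mu_{P^*}$ conditioned to have no bridges. Its relative entropy is therefore at most $2\beta\varepsilon|\Lambda|\le C\delta^2|P^*|$. Under $\mu$, the expected number of non-bare wires is also at most $C\delta^2|P^*|$.

Tile the torus by patches and choose one function $f$ in each. Apply (5) to both measures. Inserting independent signs for the patches and averaging over them removes terms that couple different patches. A further sign per patch allows us to take absolute values. We obtain
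$$\text{the average over patches of }\ |E_\mu W(f)-E^0_{P^*}W(f)|\ \le\ CM^2\gamma\beta .\tag{17}$$

*Locality.* In each patch take a logarithmic cutoff $\chi$, equal to 1 on $\hat Q$ and 0 outside the patch, with $\sum|\nabla\chi|^2\le C/\ln M$. Let $\tilde\chi$ be the sum of these cutoffs with independent signs.

Following [16], conjugate $\hat H^0$ by $\exp(2\sum\tilde\chi_xS^X_x)$. The Hermitian part changes by at most $C\sum|\nabla\tilde\chi|^2$ in norm. Since $\|e^{-A}\|_1\le{\rm Tr}\,e^{-{\rm Re}A}$,
$$E^0_{P^*}\prod_{p\to q}\cosh(\tilde\chi_p-\tilde\chi_q)\le e^{C\beta\sum|\nabla\tilde\chi|^2}\,Z^0/Z^0_{P^*}.$$
Here $Z^0/Z^0_{P^*}\le e^{2\beta\varepsilon|\Lambda|}Z/Z_{P^*}\le e^{C\gamma^2|P^*|}$, by Jensen's inequality and the cluster count above.

Apply Jensen's inequality again, average over the signs, and use (17). This gives
$$\text{the average over patches of }\ E_\mu W(\chi)\ \le\ C\beta\big(1/\ln M+M^2\gamma\big).\tag{18}$$
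Our order of constants makes the right side an arbitrarily small multiple of $\beta$.

*Cells with both signs.* Put $f=\chi(1+s)/2$. Then
$$W(f)\le2W(\chi)+\tfrac12\sum_{p\to q\text{ with both ends in the patch}}(s_p-s_q)^2 .$$
Apply (16)–(18), choosing the worst profile in each patch, and discard the non-bare wires. For at least nine tenths of the patches, every profile with $N/20$ ports of each sign in $\hat Q$ satisfies
$$E_\mu\sum_{\text{bare }p\to q\text{ with both ends in the patch}}(s_p-s_q)^2\ge c_3\beta .\tag{19}$$
By translation invariance, a given patch has this property with probability at least $0.9$ over the pattern. For $Q\in\Gamma$, the wires in (19) are also free wires of $P$.

*Mixed cells.* Put $t_1=10^{-4}r^2$. Call a port of $\hat Q$ *proper* if its outgoing wire is bare, ends in the patch, and lasts at least $t_1$. The first two conditions fail rarely, by the bridge count and (18).

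A bare wire returns to its own block with probability $o(1)$, by (15). It meets the selected block of another box before time $t_1$ with probability at most $(t_1/\beta)(2N/r^2)$, averaged over the pattern. So on average at most $N/100$ ports are improper. For a fraction at least $0.6$ of the patterns, the $\mu$-expected number of improper ports is at most $N/40$.

Now let wires refer to $P$. Let $x_\tau$ be the point reached from the port $p$ after time $\tau$, and let $y_\tau$ be its right neighbour. Suppose $p$ is proper, $y_\tau$ is off its wire, and $x_\tau\leftrightarrow y_\tau$. Adding a bridge between these points leaves the weight unchanged. It makes the wire non-free, and it is the only bridge on that wire. The Mecke formula for Poisson processes gives
$$\mu(\text{the wire from }p\text{ is not free})\ge\varepsilon\int_0^{t_1}\mu(p\text{ proper},\ y_\tau\text{ off the wire},\ x_\tau\leftrightarrow y_\tau)\,d\tau .$$

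Following the lines for time $\tau$ is a bijection of the sites, so the configuration seen from $x_\tau$ again has law $\mu$. By (15), the integrand is at least $\mu(p\text{ proper})-o(1)$. Any $N/20$ mixed ports thus contribute at least $c\delta^2\beta$ to $E_\mu X$.

For each cell of $\Gamma$, both conclusions hold for at least half of the patterns. The contributions of different cells involve different wires, so they add. ∎

### B. Spontaneous magnetization and Curie temperature

To turn Lemma 7 into a probability bound, we select blocks in which the dynamics happens to symmetrize the spins.

Choose $\tau_0\in[\frac12w^{-3},w^{-3}]$ so that $\beta/\tau_0$ is an even integer. Consider the marks touching a block during $[-\tau_0,0]$. For some $\kappa=\kappa(w)>0$, their Poisson law is a mixture with a component of weight $\kappa$ in which:

- there are no bridges and no marks on boundary edges;
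- the crosses produce a uniform permutation of the block.

We choose this component invariant under time reversal. A block is a *candidate* if this component is used. A box is *poor* if it has fewer than $(1-\eta)\kappa n_b$ candidates, where the constant $\eta>0$ is fixed below. Appendix D shows that
$$\mu(n\text{ given boxes are poor})\le e^{-\beta n}.\tag{20}$$

In each box, choose one candidate uniformly, if there is one. Let $s$ be its mean spin at time zero. A cell is *defective* if its patch contains a poor box, or if it is frustrated by this profile.

**Proposition 8.** *There is $c>0$ such that any $n$ given cells are all defective with probability at most $e^{-c\beta n}$.*

*Proof.* By passing to a fixed fraction of the cells and using (20), we may assume that the patches are disjoint and contain no poor box. Let $n_*=|P|/w^2$ be the number of boxes in them. Let $\varrho_P$ be the reduced Gibbs density matrix on $P$. Its entries are nonnegative.

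Let $|s\rangle$ be the product of the normalized symmetric block states with mean spins $s$. A uniform permutation averages to the projection onto symmetric states. Restoring the ordinary evolution on the edges touching a block costs at most a factor $e^{Cw^2\tau_0}\le e^{C/w}$, entry by entry.

Hence the probability that the blocks of $P$ are candidates with profile $s$ is at most $(\kappa e^{C/w})^{n_*}\langle s|\varrho_P|s\rangle$. They are then chosen with probability at most $((1-\eta)\kappa n_b)^{-n_*}$. The probability we want is therefore at most
$$\Big(\frac{e^{C/w}}{1-\eta}\Big)^{n_*}\ \underset{\text{patterns }P}{\rm average}\ \sum_{s\text{ frustrating}}\langle s|\varrho_P|s\rangle .\tag{21}$$

Moving one block changes $X(s)$, and hence $G(P)$, by at most $Cw^2$. By McDiarmid's bounded differences inequality, $G(P)$ is less than half the bound of Lemma 7 for a fraction at most $e^{-c_4n_*}$ of the patterns, where $c_4=c\delta^4/M^4$. For these patterns, bound the sum in (21) by 1. With $\eta$ small and $w$ large, they contribute at most $e^{-c_4n_*/2}$.

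For the other patterns, use the coherent state
$$|\theta\rangle=\bigotimes_p\Big(\cos\tfrac{\theta_p}2\,|{\uparrow}\rangle+\sin\tfrac{\theta_p}2\,|{\downarrow}\rangle\Big),\qquad\cos\theta_p=s_p .$$
A binomial law with $w^2$ trials has mass at least $1/(w^2+1)$ at its mode. Positivity of the entries then gives $\langle s|\varrho_P|s\rangle\le(w^2+1)^{n_*}\langle\theta|\varrho_P|\theta\rangle$.

By (3), each piece contributes the factor $\prod\cos\frac\theta2+\prod\sin\frac\theta2$, with the products taken over its wire ends. For a free wire this is
$$\cos\tfrac{\theta_p-\theta_q}2\le e^{-(s_p-s_q)^2/8}.$$
Any other piece has at least four ends. Hölder's inequality bounds its factor by the product over its ends of
$$\big(\cos^4\tfrac\theta2+\sin^4\tfrac\theta2\big)^{1/4}\le e^{-(1-s^2)/8}.$$
Since $Z_P\le Z$, we conclude that $\langle\theta|\varrho_P|\theta\rangle\le E_P\,e^{-X(s)/8}$.

The variable $X(s)\ge0$ is a constant plus a bounded number of statistics covered by Lemma 1(a). By (5) and (15),
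$$E_PX(s)\ge G(P)-C|P|/w\ge c\delta^2\beta n .$$
Apply (4) and Hölder's inequality, with $\zeta$ a small multiple of $\delta^2/M^2$. This gives
$$E_P\,e^{-X(s)/8}\le E_P\,e^{-\zeta X(s)}\le\exp(-c\delta^4\beta n/M^2).$$

The remaining factors in (21), including the $(w^2+1)^{n_*}$ profiles, total at most $\exp(CM^2\beta n\,w^{-2}\ln w)$. This is negligible for large $w$. ∎

*Proof of the Theorem.* Label a cell $+$ or $-$ if at least 90% of its ports have that sign. A non-defective cell and its eight neighbours all carry the same label.

Suppose two cells $Q,Q'$ do not share a label. Then a set of defective cells, connected with diagonal steps allowed, must contain or surround one of them, or wind around the torus. By Proposition 8 and the Peierls count, this has probability at most $\frac14$, uniformly in $Q$, $Q'$ and $\Lambda$.

If no cluster meets both cells at time zero, flipping the clusters that meet $Q$ reverses its label and leaves that of $Q'$ unchanged. In that case the labels agree with conditional probability at most $\frac12$. So some cluster meets both cells with probability at least $\frac12$, and
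$$\sum_{x\in Q,\ y\in Q'}\langle\sigma_x\sigma_y\rangle\ge\tfrac12 .$$
It follows that $\langle(|\Lambda|^{-1}\sum_x\sigma_x)^2\rangle\ge1/(2r^4)$ on arbitrarily large tori. The total $S^Z$ commutes with $H$, so this long-range order implies $\sigma>0$ [17]. ∎

### C. Comparison with the decoupling approximation

The bound has the same power of $\ln(1/\Delta)$ as the prediction of [3]. The steep rise of $T_{\rm C}$ at small anisotropy is therefore a property of the exact model.

The double logarithm comes from Lemma 6. Segments need $D\gtrsim\ln\beta$ points, so that failure probabilities outweigh the powers of $\beta$ lost in Lemma 5. At the same time, $D$ times the resistance across distance $R$, which is of order $\ln R/\beta$, must be small. Together these conditions restrict the proof to $\ln R\lesssim\beta/\ln\beta$.

## V. Conclusion

We proved that the planar easy-axis spin-1/2 ferromagnet is spontaneously magnetized at temperatures of order $J/[\ln(1/\Delta)\ln\ln(1/\Delta)]$, without any decoupling. Two steps go beyond the pin method of [9]. The multiscale inequality (9) carries the walk across walls of holes. The concentration bound (4) turns averaged information into a Peierls estimate, in place of chessboard estimates.

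The double logarithm remains to be removed, and we prove neither a matching upper bound nor the predicted constant $\pi$. The argument also does not cover $T<\Delta^{1/10}J$ or a transverse field.

## Appendix A: Proof of Lemma 1

Associate with an operator $A$ the polynomial $\langle y|A|x\rangle$. Call $A$ *admissible* if this polynomial has no zero when all variables lie in the open unit disc. The following are admissible for $0\le v\le1$.

- The operator $(1-v)+vX_{12}$. A zero would require $(1+x_1y_1)(1+x_2y_2)/[(1+x_1y_2)(1+x_2y_1)]<0$. This is a cross-ratio. It is negative only if the points $x_i$ and $-1/y_i$ alternate on a circle, which is impossible because the unit circle separates the two pairs.
- The anisotropy factor, with polynomial $1+v(x_1y_1+x_2y_2)+x_1y_1x_2y_2$.

Products and partial traces are built from contractions $a+bx+cy+dxy\mapsto a+d$. Setting $x=y$ shows that $a\ne0$ and $|d|\le|a|$, so $a+vd\ne0$ for $v<1$. By Hurwitz's theorem, contractions and limits preserve admissibility unless they give the zero polynomial. The Trotter formula now shows that (3) has no zero in the polydisc.

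Put $x_p=\sqrt\zeta\,a_p$ and $y_q=\sqrt\zeta\,b_q$. The expectation in (3) is then a polynomial in $\zeta$ of degree at most $|P|$, with no zero in $|\zeta|<1$. Factorizing it shows that its logarithm is $\zeta E_PF+O(\zeta^2|P|)$ for $|\zeta|\le\frac12$.

The product inside the expectation equals $\exp(\zeta F+O(\zeta^2|P|))$. This proves (4). The entropy inequality with $\zeta=\pm\gamma$ then gives (5).

For $\varepsilon=0$, replace the disc by the right half-plane. The cross-ratio argument is unchanged. A real orthogonal change of spin basis maps the half-plane to the disc and preserves contractions. A random pin has polynomial $1+(1-\alpha)xy$, which is admissible for the half-plane.

Set $x=\xi$ on $V$ and $y=\xi'$ on $V'$, and let the other variables tend to zero. If $N'$ is the count in (b), then $E(1+\xi\xi')^{N'}\ne0$ for ${\rm Re}\,\xi,{\rm Re}\,\xi'>0$. The generating function of $N'$ therefore has only real zeros, which proves (b). ∎

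## Appendix B: Proof of Lemma 2

Following the lines from a fixed set of time-zero sites reveals only the edges touching them. The other crosses remain Poisson. These lines are exactly the holes if they close into unpinned loops and all other loops are pinned. This proves the first statement.

Take the available points at the finitely many times that carry pins or $z$. Let $\Pi$ be the permutation matrix sending each point to its successor at the next such time.

A random transposition is a rank-one perturbation of the identity, so its expected minors equal the minors of its mean. By Cauchy–Binet, the same holds for $\Pi$ under the unconditioned Poisson law. The mean $E\Pi$ is the kernel of the walk.

Let $U$ be the set of unpinned points. Then $\det(1-\Pi_{UU})$ is the indicator that every loop has a pin. By Cramer's rule, its product with the indicator that $q$ is the next pin after $z$ is a fixed linear combination of minors of $\Pi$. Taking expectations and dividing gives Cramer's formula for $K(z,q)$. ∎

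## Appendix C: Proof of Lemma 4

Connectivity of holes includes diagonal steps. Call $B$ good if the following hold.

1. At no time does a connected set of at most $2D$ sites, meeting the $5\times5$ array around $B$, contain $k$ holes.
2. No time-ordered path of crosses moves a distance $r_0$ from $B$ within one period.
3. Each segment in $B$ is touched by fewer than $20k$ crosses during $[0,\lambda]$.

By (8), condition 1 fails with $k-1$ holes at a given place and time with probability at most $C^D(4k\rho)^{k-1}\le e^{-D}$. Take a time grid of spacing $\beta^{-200}$. Except with probability $\beta^{-150}$, each grid interval contains at most one cross near $B$. A union bound then gives condition 1 at all times. Conditions 2 and 3 follow from Poisson domination. Thus $B$ is good with probability at least $1-\beta^{-100}$.

*Spatial bounds.* Call a site *open* if it is available and not enclosed by a component of holes. By condition 1, these components have fewer than $k$ sites. Also, any $D$ consecutive sites in a row include fewer than $k$ non-open sites.

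The exterior boundary of an outermost component $\mathcal C$ is open and nearest-neighbour connected [18]. Extend $u$ from the open sites by giving $\mathcal C$ and its interior the value at one boundary site. Let $\bar u_a(B)$ be the space-time mean over $B$ of the extension of $u\wedge a$.

The $\ell^1$ norm of the extended gradient is at most $\sum_e\omega_e|\nabla_e(u\wedge a)|$, summed over available edges. Here $\omega_e\le C(1+|\mathcal C|)$ for the largest component $\mathcal C$ within distance 2 of $e$. By (8), $E\omega_e^2\le C$, with sizes capped at $k$. Cauchy–Schwarz gives the first bound in Lemma 4(1), where $\Theta_B$ is a constant times the space-time mean of $\omega_e^2$ near $B$.

Let $e(\tau)$ be the integrand of $\mathcal E_B(u)$. The Riesz potential bound shows that the oscillation of $u$ over open sites in the $3\times3$ array is at most $Ck\sqrt{e(\tau)\ln r_0}$.

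*Temporal bounds.* Along a slot, $|\partial_\tau u|\le\sum|\nabla u|$, summed over adjacent available edges. The slots starting in $B$, omitting one that may meet the extra pin, therefore have total variation at most $Cr_0\sqrt{\beta\mathcal E_B}$.

At any two times, at least $r_0^2/2$ of these slots are open at both. One of them thus varies by at most $C\sqrt{\beta\mathcal E_B}/r_0$. Averaging over the second time gives, at every open point,
$$|u(x,\tau)-\bar u(B)|\le(\ln\beta)^2\sqrt{e(\tau)}+\beta^{-1/3}\sqrt{\mathcal E_B}.\tag{22}$$
This completes the proof of Lemma 4(1).

All but $50k$ points of a segment meet neither a cross nor the extra pin during $[0,\lambda]$, and are open for half of that interval. Integrating along their slots and using (22) proves Lemma 4(2).

*A fixed point.* Put $t_2=(\ln\beta)^{1/4}$ and $t_3=(\ln\beta)^{12}$. Consider the region within distance $Ct_3$ of the point and within time $2t_3$ after it. For a large constant $C'$, the following hold there, except with probability $o(\rho^2)$.

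- At integer times, every ball of radius $C't_2$ has fewer than 100 holes. By (8), this fails with probability at most $Ct_3^3(Ct_2^2\rho)^{100}$.
- No time-ordered path of crosses moves a distance $C't_2/10$ in time $t_2+1$.
- Fix an integer time, a starting site, and fewer than 100 other lines within distance $C't_2$. Move a slot as if these lines were the only holes. Within time $t_2$, it spends half a time unit at distance more than 100 from all of them.

To see the last statement, note that in each time unit a bounded pattern of crosses moves the lines away, with conditional probability bounded below. The failure probability is at most $e^{-ct_2}$ for each of polylogarithmically many choices.

A slot at distance more than 100 from all holes is open. Indeed, an enclosing circuit would contain 100 connected holes, contrary to the first two statements. So every slot is open for half a time unit within any period of length $t_2+1$.

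By (22), at each available point $(x,\tau)$ in the region,
$$|u-\bar u(B)|\le C(\ln\beta)^2\int_\tau^{\tau+t_2+1}\sqrt e+\beta^{-1/3}\sqrt{\mathcal E_B},$$
provided that no pin intervenes.

The function $u$ is a martingale along the walk. By Poisson domination, outside an event of probability $o(\rho^2)$, the walk leaves the region with probability $o(\rho^2)$. Average the last bound over the first $t_3$ time units of the walk. The resulting error is at most $(\ln\beta)^3\sqrt{\mathcal E_B/t_3}+o(\rho^2)$, which is small enough.

Finally, any pins met after $z$ in this window have $f=0$, so they preserve the upper bound. A pin met after $z'$ has $f=1$, so it preserves the lower bound. This proves Lemma 4(3). ∎

## Appendix D: Proof of (20)

Divide the time circle into intervals of length $\tau_0$, and define candidates in each. Let $O$ be the evolution operator over one interval, restricted to the event that the given boxes are poor. It is real and symmetric, by time reversal. Hölder's inequality for traces gives
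$$\mu(\text{poor in one interval})=\frac{{\rm Tr}\,(Oe^{-(\beta-\tau_0)\hat H})}Z\le\Big(\frac{{\rm Tr}\,O^{\beta/\tau_0}}Z\Big)^{\tau_0/\beta}=\mu(\text{poor in all intervals})^{\tau_0/\beta}.$$

Let $\ell\ge\beta^4$ be the side of a box, and let $N_\partial$ be the number of crosses on the boundaries of the $n$ boxes. At most $n\ell^2+2N_\partial$ clusters meet these boxes. Given the marks not inside them, the inside law thus has density at most $2^{n\ell^2+2N_\partial}$ relative to the Poisson law. By domination, $E\,4^{N_\partial}\le e^{C\beta\ell n}$.

Under the Poisson law the candidates are independent. Hoeffding's inequality therefore gives
$$\mu(\text{poor in all intervals})\le\exp\big[n\big(\ell^2+C\beta\ell-c(w,\eta)\,\ell^2\beta/\tau_0\big)\big].$$
For large $\beta$, this implies (20). ∎
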